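# The defocusing fractional NLS on the circle is well-posed below the pseudo-Galilean threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cubic Schrödinger equation on $\mathbb T$ with dispersion $(-\Delta)^\alpha$, $\frac12<\alpha<1$, is known to be well-posed in $H^s$ for $s\ge\frac{1-\alpha}2$, and this range was expected to be optimal. We prove that for every $\alpha$ the defocusing equation is locally well-posed strictly below this threshold. For $\alpha$ close to $1$ it is globally well-posed in $L^2$, which is sharp. Below the threshold the flow is not uniformly continuous, and the stability estimate behind our theorem is false for the focusing equation. The main tool is a new bound for the integrable defocusing NLS: its linearized flow grows at most polynomially in time and in the mass, uniformly in the period.

## 1. Introduction

Let $\frac12<\alpha<1$, $\omega(\xi)=|\xi|^{2\alpha}$ and $\sigma=\frac{1-\alpha}2$. We study
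$$iu_t=\omega(D)u+\mu|u|^2u,\qquad u(0)=f,\qquad x\in\mathbb T. \tag{1}$$
The sign $\mu=1$ is defocusing and $\mu=-1$ is focusing. Smooth solutions are global for both signs.

### Previous results

Demirbas, Erdoğan and Tzirakis [5] proved local well-posedness for $s>\sigma$ and global well-posedness for $s>\frac{10\alpha+1}{12}$. They expected $s\geq\sigma$ to be the optimal range for the local theory.

Cho, Hwang, Kwon and Lee [2] reached the endpoint $s=\sigma$, known as the pseudo-Galilean exponent. On the line they also showed that uniform continuity fails below it.

Megretski and Skouloudis [11] proved global well-posedness of the defocusing equation for all $s\ge\sigma$. They showed that the flow is not $C^3$ for $s<\sigma$ and conjectured that $\sigma$ is sharp. They left the failure of uniform continuity on $\mathbb T$ open.

To my knowledge, no well-posedness result in $H^s$ with $s<\sigma$ was known.

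### New results

The Bourgain spaces $X^{r,b}$, and the meaning of the nonlinearity in them, are given in Section 3.

**Theorem 1.** Let $\mu=1$. For every $\alpha_0\in(\frac12,1)$ there are $0<\delta<\rho$ and $b>\frac12$ with the following property. Let $\alpha_0\le\alpha<1$, $\max(0,\sigma-\delta)\le s\le\sigma$ and $R\ge1$. Then there is $T>0$ such that, on the ball $\|f\|_{H^s}\le R$:

1. Equation (1) has a unique solution in $C([0,T];H^s)\cap X^{\sigma-\rho,b}$. It conserves mass, and it is the classical solution when $f$ is smooth.
2. The map $f\mapsto u$ is continuous from $H^s$ to $C([0,T];H^s)$.
3. Any two solutions satisfy $\sup_{t\le T}\|u(t)-\tilde u(t)\|_{H^{-\rho}}\le C_R\|f-\tilde f\|_{L^2}$.

**Corollary.** There is $\alpha_*<1$ such that for $\alpha_*\le\alpha<1$ the defocusing equation is globally well-posed in $H^s(\mathbb T)$ for every $s\ge0$.

The range $s\ge0$ is optimal, by the two-mode example of [4]. For $s<0$ the data $1+e^{ikx}$ tend to $1$ in $H^s$. Their Picard series converge in the Wiener algebra for a short time independent of $k$, and the nonresonant terms vanish as $k\to\infty$. The zero mode therefore tends to $e^{-3it}$, whereas the solution with datum $1$ is $e^{-it}$.

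Theorem 1 rests on the following result.

**Theorem 2.** There is an absolute constant $C_0$ with the following property. Let $q$ be a smooth solution of $iq_t=-q_{xx}+2|q|^2q$ on $\mathbb R/\ell\mathbb Z$, with $\ell\ge1$ and mass $M=\int_0^\ell|q|^2$. Then every solution $w$ of the equation linearized at $q$ satisfies
$$\|w(t)\|_{L^2}\le C_0\big(1+(1+M)^2|t|\big)^{C_0}\|w(0)\|_{L^2}.$$

Iterating the local theory gives only an exponential bound. On a fixed circle, Birkhoff coordinates control the growth in time, with constants depending on the data (see, for example, [7]). We need the polynomial dependence on $M$ and the uniformity in $\ell$.

The last theorem shows what does change at $s=\sigma$.

**Theorem 3.** Let $\frac12<\alpha<1$, $0\le s<\sigma$ and $R,T>0$. Consider smooth data with $\|f\|_{H^s}\le R$.

1. For $\mu=\pm1$, the solution map is not uniformly continuous from $H^s$ to $C([0,T];H^s)$.
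2. For $\mu=-1$, there are no $r,C$ such that $\sup_{t\le T}\|u(t)-\tilde u(t)\|_{H^{-r}}\le C\|f-\tilde f\|_{H^r}$ for all such data.

The definition of well-posedness in [11] includes uniform continuity, so part 1 proves the conjecture made there. Theorem 1 shows that $\sigma$ is nevertheless not the threshold for existence, uniqueness and continuous dependence.

The constants $\delta$ and $1-\alpha_*$ are effective but small. I do not determine the optimal $s$ for all $\alpha$, and the results below $\sigma$ are global in time only for $\alpha\ge\alpha_*$. Whether the focusing flow is continuous below $\sigma$ remains open.

### Method

Near frequency $N$, equation (1) resembles a cubic NLS of mass $N^{2(\sigma-s)}$. We cut the frequency axis at points where $f$ has little mass. Up to errors $N^{-\rho}$, the resulting blocks evolve independently, and each high block follows an exact NLS.

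An exponential stability bound would overwhelm these errors. Theorem 2 loses only $N^{C(\sigma-s)}$, so an induction on Galerkin truncations closes. The comparison of truncations goes back to Bourgain [1].

## 2. Proof of Theorem 2

By scaling, we may assume $M\le1$ and prove $\|w(t)\|_2\lesssim\langle t\rangle^C\|w(0)\|_2$. We may take $w$ smooth. We regard $q$ and $w$ as periodic functions on $\mathbb R$.

We use the Lax pair of Zakharov and Shabat [13] and a representation of $w$ by squared eigenfunctions, an idea going back to Kaup [10]. The integrand in this representation can be exponentially large. Lemma 5 extracts the cancellation, by a contour deformation in the spirit of [6].

### 2.1. Weyl solutions

Write $\lambda=\xi+i\eta$, $J=\operatorname{diag}(1,-1)$ and $Q=\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix}$. The NLS is the compatibility condition for $\psi_x=U\psi$, $\psi_t=V\psi$, where
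$$U=-i\lambda J+Q,\qquad V=-2i\lambda^2J+2\lambda Q+iJ(Q_x-Q^2).$$
Let $\mathcal T(x,t;y;\lambda)$ be the transfer matrix from $(y,0)$ to $(x,t)$. It is entire in $\lambda$ and has determinant $1$. The defocusing sign gives
$$\partial_x(|\psi_2|^2-|\psi_1|^2)=-2\eta|\psi|^2. \tag{2}$$

Let $\eta>0$. By (2), no Floquet multiplier has modulus one. Hence there are Floquet solutions $\psi_\pm$ of both equations that decay exponentially as $x\to\pm\infty$. Integrating (2) over half-lines gives
$$\psi_+=\phi\binom{m_+}{1},\qquad \psi_-\parallel\binom1{m_-},\qquad |m_\pm|<1.$$
The functions $m_\pm$ are periodic in $x$ and holomorphic in $\lambda$. We have
$$(\partial_x+2i\lambda)m_+=q-\bar qm_+^2,\qquad(\partial_x-2i\lambda)m_-=\bar q-qm_-^2, \tag{3}$$
$$\phi_x/\phi=i\lambda+\bar qm_+,\qquad \phi_t/\phi=2i\lambda^2+i|q|^2+(2\lambda\bar q-i\bar q_x)m_+. \tag{4}$$

Let $\Pi_\pm$ be the projection onto $\psi_\pm$ along $\psi_\mp$. Put
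$$G=\begin{pmatrix}1&m_+\\m_-&1\end{pmatrix},\qquad \Sigma=\Pi_--\Pi_+=\frac1{1-m_+m_-}\begin{pmatrix}1+m_+m_-&-2m_+\\2m_-&-1-m_+m_-\end{pmatrix}.$$
Define linear maps on $2\times2$ matrices by
$$\mathcal EZ=\mathcal TZ\mathcal T^{-1},\qquad\mathcal A_\pm Z=\mathcal E\big(\Pi_\pm(y,0)Z\Pi_\mp(y,0)\big),\qquad \mathcal A_0=\mathcal E-\mathcal A_+-\mathcal A_-.$$
Then $\mathcal A_0Z=\sum_\pm\operatorname{tr}(Z\Pi_\pm(y,0))\,\Pi_\pm(x,t)$. The function
$$h(\lambda)=\log|\phi(x,t)/\phi(y,0)|$$
is harmonic for $\eta>0$.

The matrices $U,V,\mathcal T$ obey $Z(\bar\lambda)=S\overline{Z(\lambda)}S$, where $S=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. We extend the other matrix functions to $\eta<0$ by this rule, and we extend $h$ evenly. Let $\Gamma$ be the positively oriented boundary of the strip $|\eta|<1$, and write $\oint=\int_\Gamma$.

**Lemma 4.** Let $d=1+|t|+|x-y|$.

1. For $0<\eta\le3$, we have $|h|\lesssim d\langle\xi\rangle$ and $\|\mathcal T\|\lesssim\eta^{-2}e^{|h|}$.
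2. For $|\eta|\le2$, we have $\log\|\mathcal T\|\lesssim d\langle\xi\rangle$.
3. On $\Gamma$, we have $\|\Pi_\pm\|+\|\mathcal A_0\|\lesssim1$ and $\|\mathcal A_\pm\|\lesssim e^{\pm2h}$. If also $\pm(x-y)\ge-1$, then $\pm h\le-|x-y|+C\langle t\rangle\langle\xi\rangle$.

*Proof.* Let $0<\eta\le3$. Since $\int_x^{x+1}|q|\le1$, (4) shows that $\log|\phi|$ varies by $O(1)$ on unit $x$-intervals. Integrating (2) over $[x,x+1]$ then gives $1-|m_+|^2\gtrsim\eta$. Thus
$$|\det(\psi_-,\psi_+)|\gtrsim\eta|\psi_-||\psi_+|,\qquad \|\Pi_\pm\|\lesssim\eta^{-1}.$$

Next, integrate the second equation of (4) against a unit bump function $\chi(x)$. Move the derivative off $\bar q_x$ and use (3). This gives
$$\Big|\partial_t\int\chi\log|\phi|\,dx\Big|\lesssim\langle\xi\rangle,$$
and the bound on $h$ follows.

Between $(y,0)$ and $(x,t)$, the length $|\psi_+|$ changes by a factor comparable to $e^h$. Since the determinant is constant, $|\psi_-|$ changes by a factor $O(\eta^{-1}e^{-h})$. This gives the bounds on $\mathcal T$ and $\mathcal A_\pm$.

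Part 2 follows from the sub-mean inequality for $\log\|\mathcal T\|$ on unit discs, because $\log|\eta|$ is locally integrable.

Finally, let $\eta=1$. Then $|\phi|^2(1-|m_+|^2)$ is comparable to $|\phi|^2$, and by (2) its product with $e^{2x}$ decreases in $x$. This gives the last claim. ∎

### 2.2. The cancellation

**Lemma 5.** For $l=0,1,2$, we have $\big\|\oint\lambda^le^{-\lambda^2}\mathcal A_\pm\,d\lambda\big\|\lesssim d^{C}$.

*Proof.* Put $\varphi=\lambda^le^{-\lambda^2}$. Since $\oint\varphi\mathcal E\,d\lambda=0$ and $\mathcal A_0$ is bounded, it suffices to treat $\mathcal A_+$.

Take $\Xi=C'd$ with $C'$ large. By Lemma 4, the part of $\Gamma$ with $|\xi|\ge\Xi$ contributes $O(1)$. Also $\varphi\mathcal E=O(1)$ on the segments $\xi=\pm\Xi$, $|\eta|\le1$.

Let $\eta_0=d^{-4}/4$ and $\mathcal R=[-\Xi,\Xi]\times[\eta_0,1]$. The gradient estimate for harmonic functions gives $|\nabla h|\lesssim d^6$ on $\mathcal R$. Apply Sard's theorem and the coarea formula, both in $\mathcal R$ and on its sides. We obtain $\tau\in[0,1]$ such that $\{h=\tau\}\cap\mathcal R$ is a smooth one-manifold with these properties:

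- it is transverse to the sides and misses the corners;
- its length and its number of endpoints are $O(d^7)$.

On this level set, $\|\mathcal T\|\lesssim\eta_0^{-2}$.

By part 3 of Lemma 4, $\mathcal A_+=\mathbf 1_{h>\tau}\mathcal E+O(1)$ on $\Gamma$. Let $\mathcal F$ be an entire primitive of $\varphi\mathcal E$. Up to $O(1)$, our integral equals
$$\sum_z\pm\big(\mathcal F(z)-\mathcal F(\bar z)\big),$$
where $z$ runs over the endpoints on the top side of $\mathcal R$. Orient the level arcs so that $\{h>\tau\}$ lies to their left. The sign then records whether an arc begins or ends at $z$. There are three kinds of arc to consider.

*Top to top.* The two signs are opposite. The contribution is therefore given by integrals of $\varphi\mathcal E$ over the arc and its reflection.

*Top to a vertical side.* Join $z$ to $\bar z$ by the arc, a segment of $\xi=\pm\Xi$, and the reflected arc.

*Top to a point $z_0$ of the bottom.* Join $z$ to $\bar z$ by the arc, the segment $[z_0,\bar z_0]$, and the reflected arc. To bound the integrand on the segment we use Beurling's projection estimate [8, Chapter III]. It states that if $g$ is subharmonic, $g\le L$ on the disc $|\lambda-z_0|\le\frac12$, and $g\le0$ on a curve joining the centre to the boundary, then $g(\lambda)\le CL|\lambda-z_0|^{1/2}$. Apply it to $g=\log\|\mathcal T\|-\log(C\eta_0^{-2})$, with $L\lesssim d^2$. Since $d^2\eta_0^{1/2}\le1$, we get $\|\mathcal T\|\lesssim\eta_0^{-2}$ on the segment.

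On all these paths $\|\varphi\mathcal E\|\lesssim\eta_0^{-4}$, and their total length is $O(d^7)$. ∎

### 2.3. A formula for $w$

Let a dot denote $\partial_\varepsilon|_{\varepsilon=0}$ along the solutions with data $q(0)+\varepsilon w(0)$, and put $W=\dot Q$. For $\eta>0$ define
$$\Psi=\mathcal T(x,t;0)G(0,0),\qquad Y=\dot\Psi\Psi^{-1},$$
and extend $Y$ by symmetry. Set $c=\frac12\operatorname{tr}(Y\Sigma)$ and $p=\frac12\operatorname{tr}(W\Sigma)$. Then
$$Y_x=[U,Y]+W,\qquad c_x=p,\qquad c_t=\tfrac12\operatorname{tr}(\dot V\Sigma).$$

Since $\Psi$ is $G$ times a diagonal matrix, $Y-\dot GG^{-1}$ is a linear combination of $I$ and $\Sigma$. In particular $\Pi_\pm Y\Pi_\mp$ is periodic. Moreover $\partial_y(\mathcal A_\pm Y(y,0))=\mathcal A_\pm W(y,0)$, and $\mathcal A_\pm\to0$ as $y\to\mp\infty$.

For any $y_0$, differentiate $\Psi(x,t)=\mathcal T(x,t;y_0)\Psi(y_0,0)$ in $\varepsilon$. On $\Gamma$ this gives
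$$Y_{12}(x,t)=\Big[\dot{\mathcal T}\mathcal T^{-1}+\int_{-\infty}^{y_0}\mathcal A_+W(y,0)\,dy-\int_{y_0}^\infty\mathcal A_-W(y,0)\,dy+c(y_0,0)\Sigma(x,t)\Big]_{12}. \tag{5}$$

We need asymptotics as $|\lambda|\to\infty$ with $|\eta|\ge1$. They are used only qualitatively, so their constants may depend on $q,w,x,t$. The contraction principle applied to (3) gives, for $\eta\ge1$,
$$m_+=\frac q{2i\lambda}+O(\lambda^{-2}),\qquad m_-=-\frac{\bar q}{2i\lambda}+O(\lambda^{-2}),$$
and these expansions may be differentiated in $\varepsilon$. Hence
$$\Sigma=\operatorname{sgn}(\eta)(J+iQ/\lambda)+O(\lambda^{-2}).$$
Since $\dot V=2\lambda W+iJW_x-i\operatorname{tr}(WQ)J$, the terms of order one in $\operatorname{tr}(\dot V\Sigma)$ cancel. Thus $c(0,0)$, $c_x$ and $c_t$ are all $O(\lambda^{-1})$. In both half-planes we obtain
$$c=O(\lambda^{-1}),\qquad Y_{12}=\frac w{2i\lambda}+O(\lambda^{-2}).$$

Let $\varphi_k(\lambda)=\pi^{-1/2}e^{-(\lambda-k)^2}$ for $k\in\mathbb R$. Suppose $l\in\{0,1\}$ and $F=F_0\lambda^{-1-l}+O(\lambda^{-2-l})$ is holomorphic in $|\eta|\ge1$. Then
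$$\int_{\mathbb R}k^l\oint\varphi_kF\,d\lambda\,dk=2\pi iF_0. \tag{6}$$
For the leading term this is the residue theorem. For the remainder, use $\int k^l\varphi_k\,dk=\lambda^l$ and push the two lines to infinity. In particular,
$$\pi w(x,t)=\int_{\mathbb R}\oint\varphi_kY_{12}(x,t)\,d\lambda\,dk.$$

For each $k$, insert (5) with $y_0=x+4kt+z$, and average over $z$ with a smooth probability density on $[-1,1]$. The term $\dot{\mathcal T}\mathcal T^{-1}$ is entire and grows at most exponentially in the strip, so it drops out. We are left with a diagonal term, containing $c$, and the main term.

### 2.4. The diagonal term

Let $p_0$ be the mean of $p(\cdot,0)$. Then
$$c(y_0,0)=c(x,0)+4kt\,p_0+O\big(\|p(\cdot,0)\|_{L^1(0,\ell)}\big).$$
By (6), the first summand contributes zero. The second contributes a constant multiple of $t\,q(x,t)\,\ell^{-1}\operatorname{Re}\langle w(0),q(0)\rangle$, whose $L^2$ norm is $O(|t|\|w(0)\|_2)$.

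For the third summand, put $\mathfrak m=|m_+|+|m_-|$, evaluated at $\xi+i$. On $\Gamma$ we have $|p|\lesssim|w|\mathfrak m$ and $|\Sigma_{12}|\lesssim\mathfrak m$. So its contribution has $L^2$ norm at most
$$C\|w(0)\|_2\int\|\mathfrak m(\cdot,0)\|_2\|\mathfrak m(\cdot,t)\|_2\,d\xi.$$
For $\eta=1$, the periodic kernel of $(\partial_x+2i\lambda)^{-1}$ has $L^2$ norm at most $\frac12\sqrt{\coth\ell}<\frac23$. Since $\|\bar qm_+^2\|_1\le\|m_+\|_2$, equation (3) gives
$$\|m_+\|_2\le3\|(\partial_x+2i\lambda)^{-1}q\|_2.$$
By Plancherel, $\int\|m_+\|_2^2\,d\xi\lesssim1$, and the same holds for $m_-$. The third contribution is therefore $O(\|w(0)\|_2)$.

### 2.5. The main term

This term is $\int K_kw(0)\,dk$, where
$$K_kw(0)(x)=\int_{\mathbb R}[\mathcal K_k(x,y)W(y,0)]_{12}\,dy,\qquad \mathcal K_k=\oint\varphi_k\big[\vartheta\mathcal A_+-(1-\vartheta)\mathcal A_-\big]d\lambda.$$
Here $\vartheta=\vartheta(y-x-4kt)$, where $\vartheta$ is smooth, equal to $1$ on $(-\infty,-1]$ and equal to $0$ on $[1,\infty)$.

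First let $k=0$. We have
$$\partial_x\mathcal A_\pm Z=[U(x,t),\mathcal A_\pm Z],\qquad\partial_y\mathcal A_\pm Z=-\mathcal A_\pm[U(y,0),Z].$$
Use Lemma 5 when $|x-y|\le C\langle t\rangle^2$, and part 3 of Lemma 4 otherwise. For $i,j\in\{0,1\}$ this gives
$$\|\partial_x^i\partial_y^j\mathcal K_0\|\lesssim\langle t\rangle^Ce^{-|x-y|/\langle t\rangle^2}(1+|q(x,t)|)(1+|q(y,0)|).$$
On the circle, convolution with this exponential maps $L^1+L^2$ to $L^2\cap L^\infty$ with norm $O(\langle t\rangle^2)$. So the right side is the kernel of an $L^2$-bounded operator. Hence $K_0:H^{-1}\to H^1$ has norm $O(\langle t\rangle^C)$.

For general $k$, apply the Galilean transformation
$$\tilde q=e^{2i\zeta}q(x-4kt,t),\qquad\tilde\psi(x,t;\lambda)=e^{i\zeta J}\psi(x-4kt,t;\lambda+k),\qquad\zeta=kx-2k^2t.$$
It turns $\mathcal K_k$ into the kernel $\mathcal K_0$ of $\tilde q$. Although $\tilde q$ need not be periodic, Lemmas 4 and 5 apply to it. Their proofs use only (2)–(4), holomorphy in $\lambda$, the bounds $|m_\pm|<1$, and the mass on unit intervals. We conclude that
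$$\|\langle D+2k\rangle K_kg\|_2\lesssim\langle t\rangle^C\|\langle D+2k\rangle^{-1}g\|_2.$$
Finally, $\int\|\langle D+2k\rangle^{-1}g\|_2^2\,dk=\pi\|g\|_2^2$. Duality and Cauchy–Schwarz in $k$ bound the main term by $C\langle t\rangle^C\|w(0)\|_2$. This proves Theorem 2. ∎

## 3. Multilinear estimates

We return to (1) with $\mu=1$. The notation of Section 2 is no longer in force. Write $\|u\|^2=\sum|\hat u(n)|^2$, and let $P$ denote sharp Fourier projections. Set
$$\theta=\frac{2\alpha_0-1}4,\quad b=\frac12+\frac\theta{32},\quad b'=\frac12-\frac\theta{16},\quad\gamma=\frac1{20},\quad\rho=\frac{\min(\gamma/4,\theta)}{100}.$$

For an interval $I$ with $|I|\le1$, let
$$\|u\|_{X^{r,\beta}}^2=\sum_n\langle n\rangle^{2r}\|e^{it\omega(n)}\hat u(t,n)\|_{H^\beta(I)}^2,\qquad X=X^{0,b},\quad X'=X^{0,-b'}.$$
Here $H^\beta(I)$ carries the restriction norm. We use three standard facts, all uniform in $I$ [9, 12]. First, $X\subset C(I;L^2)$. Second, extension by zero is bounded on $H^\beta$ for $0\le\beta<\frac12$. Third, for $t_0\in I$,
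$$\|z\|_X\lesssim\|z(t_0)\|+|I|^{\theta/32}\|iz_t-\omega(D)z\|_{X'}. \tag{7}$$

The gauge $u\mapsto e^{2i\int_0^t\|u\|^2}u$ turns (1) into
$$iu_t=\omega(D)u+\mathcal N(u),\qquad\mathcal N(u)=(|u|^2-2\|u\|^2)u. \tag{8}$$
Call $(n_1,n_2,n_3,n_4)$ a *quadruple* if $n_1-n_2+n_3=n_4$ and either $n_1\notin\{n_2,n_4\}$ or all four entries are equal. Then
$$\widehat{\mathcal N(u)}(n_4)=\sum\pm\hat u(n_1)\overline{\hat u(n_2)}\hat u(n_3),$$
where the sum is over quadruples and the minus sign occurs only when all entries are equal.

For a set $S$ of quadruples, $\mathcal N_S$ denotes the sum restricted to $S$, and $\mathcal N_S'$ denotes its derivative. The diameter of a quadruple is $|n_1-n_2|+|n_1-n_4|$. Its two largest entries in absolute value are comparable.

For functions on $\mathbb R\times\mathbb T$ with space-time Fourier transforms $\tilde u_i$, put
$$\Lambda_S=\sum_S\int_{\tau_1-\tau_2+\tau_3=\tau_4}\prod_{i=1}^4|\tilde u_i(\tau_i,n_i)|.$$
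By duality, bounds on $\Lambda_S$ give bounds on $\mathcal N_S$ in $X'$.

**Lemma 6.** Let $\omega$ be any dispersion relation with $\omega''\ge K^{-2}$, $K\ge1$, on an interval containing all entries of $S$.

1. $\Lambda_S\lesssim K\prod\|u_i\|_{X^{0,2/5}}$.
2. If all diameters are at least $H\ge K$, then $\Lambda_S\lesssim K(K/H)^{1/4}\prod\|u_i\|_{X^{0,b'}}$.
3. Let $\omega=|\xi|^{2\alpha}$ and let all entries be $O(M)$, so that one may take $K\sim M^{2\sigma}$. If all diameters are $\gtrsim M$, then $\Lambda_S\lesssim M^{-\theta}\prod\|u_i\|_{X^{0,b'}}$.

*Proof.* Suppose $\tilde u_i\ge0$ has unit $L^2$ norm and is supported where $\langle\tau+\omega(n)\rangle\sim L_i$, with $n$ in the given interval.

By convexity, $\omega(n)+\omega(k-n)$ lies in a given interval of length $L\ge1$ for $O(KL^{1/2})$ integers $n$. Cauchy–Schwarz then gives $\|u_i\|_{L^4}^4\lesssim KL_i^{3/2}$. Hence
$$\Lambda_S\lesssim K\prod L_i^{3/8}, \tag{9}$$
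which sums to part 1.

Now suppose that the diameters are at least $H>0$. By symmetry, assume $|n_1-n_2|\ge H/2$. We have
$$\max L_i\gtrsim|\omega(n_1)-\omega(n_2)+\omega(n_3)-\omega(n_4)|\ge K^{-2}|n_1-n_2||n_1-n_4|\gtrsim H/K^2.$$
Since $|\omega'(n+j)-\omega'(n)|\ge|j|/K^2$, the same counting gives
$$\|P_{\ge H/2}(u_1\bar u_2)\|_{L^2}^2\lesssim\min(L_1,L_2)\big(1+\max(L_1,L_2)K^2/H\big),$$
and similarly for $u_3\bar u_4$. For the pair containing $\max L_i$, the summand $1$ can be dropped. Thus
$$\Lambda_S\lesssim(K^2/H)^{1/2}(1+K^2/H)^{1/2}\prod L_i^{1/2}. \tag{10}$$

In part 2, the constant in (10) is $O(K(K/H)^{1/2})$. In part 3, it is $O(M^{-2\theta})$, while $K\lesssim M^{1/2}$. Take the geometric mean of (9) and (10), with weights $\theta$ and $1-\theta$. The exponent of $L_i$ becomes $\frac12-\frac\theta8<b'$, so we can sum over the $L_i$. ∎

For the trilinear form of $\mathcal N$ we deduce
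$$\|\mathcal N(u_1,u_2,u_3)\|_{X'}\lesssim\|u_1\|_X\|u_2\|_{X^{\sigma,b}}\|u_3\|_{X^{\sigma,b}}, \tag{11}$$
and likewise with the roles of the factors permuted. To see this, split dyadically according to $M\sim\max|n_i|$. If the diameter is $\ll M$, all entries have size comparable to $M$; use part 1 and Cauchy–Schwarz in $M$. Otherwise use part 3.

Part 3 also shows that each Fourier coefficient of $\mathcal N$ is a bounded trilinear map from $X^{\sigma-\rho,b'}$ to $H^{-b'}(I)$, because $3\rho<\theta$. So for $u\in C_tL^2\cap X^{\sigma-\rho,b}$, the distribution
$$|u|^2u:=\lim_{M\to\infty}|P_{\le M}u|^2P_{\le M}u=\mathcal N(u)+2\|u\|^2u$$
exists. This is the meaning of (1) in Theorem 1. The gauge factor is $C^1$ in time and preserves this class. It therefore suffices to prove Theorem 1 for (8).

## 4. Decoupling into frequency blocks

Fix $f$ with $\|f\|_{H^s}\le R$. We choose the parameters in this order:

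1. $\delta\in(0,\rho)$ small, depending only on $\alpha_0$;
2. $N_*$ large, depending also on $R$;
3. $T\le1$ small.

Exponents denoted by $C$ depend only on $\alpha_0$. Implicit constants may also depend on $R$.

By the pigeonhole principle there are half-integers $\nu_0<\nu_1<\cdots$, with $\nu_0\in[N_*,2N_*]$, such that $1\le(\nu_{i+1}-\nu_i)\nu_i^{-2\sigma-3\gamma}\le2$ and
$$\sum_{||n|-\nu_i|\le\nu_i^{2\sigma+2\gamma}}|\hat f(n)|^2\lesssim\nu_i^{-2\sigma+2\delta-\gamma}. \tag{12}$$
Indeed, at each step there are $\gtrsim\nu_i^\gamma$ disjoint windows to choose from.

Let $N_0=\nu_0$, and let $N_j$ be the first $\nu_i\ge2N_{j-1}$. Then $N_j\le3N_{j-1}$. Put $\Delta_j=P_{\le N_j}-P_{\le N_{j-1}}$. Let $u_j$ solve the Galerkin equation
$$i\partial_tu_j=\omega(D)u_j+P_{\le N_j}\mathcal N(u_j),\qquad u_j(0)=P_{\le N_j}f.$$

Fix $j\ge1$, and write $N=N_j$ and $N'=N_{j-1}$. The *cuts* are the points $\pm\nu_i$ with $N'\le\nu_i\le N$. They divide $(-N,N)$ into the *central block* $(-N',N')$ and *outer blocks* of length $\sim N^{2\sigma+3\gamma}$. A quadruple is *crossing* if $|n_4|\le3N$ and it has entries on both sides of some cut.

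**Lemma 7.** On $I=[0,T']\subset[0,1]$, let $u$ be either $u_j$ or a solution of (8) with datum $f$. Assume $\|u\|_{X^{\sigma-\rho,b}}\le N^\rho$. Then for every set $S$ of crossing quadruples,
$$\|\mathcal N_S(u)\|_{X'}\le N^{-\sigma-\rho},\qquad\|\mathcal N_S'(u)w\|_{X'}\le N^{-\rho}\|w\|_X. \tag{13}$$
If $u=u_j$, then also
$$\sup_I\|\Delta_ju_j(t)\|\le\|\Delta_jf\|+N^{-\sigma-\rho}. \tag{14}$$

*Proof.* For $M\gtrsim N$, the hypothesis gives
$$\|P_{\lesssim M}u\|_X\lesssim M^{2\rho},\qquad\|P_{\sim M}u\|_X\lesssim M^{-\sigma+2\rho}.$$
Every quadruple below satisfies $\max|n_i|\ge N/4$ and $\min|n_i|\le3N$. Put $H=N^{2\sigma+\gamma}$ and distinguish three classes:

- Class I: the diameter is at most $H$.
- Class II: the diameter lies in $(H,N/8]$.
- Class III: the diameter exceeds $N/8$.

In classes I and II, all entries have size comparable to $N$. In class III, the diameter is comparable to $M=\max|n_i|$, and we sum dyadically in $M$. We apply parts 1, 2 and 3 of Lemma 6 to the respective classes.

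*Local mass is almost conserved.* Let $0\le m\le1$ be supported in $N/4\le|n|\le2N$, with Lipschitz constant $O(N^{-2\sigma-2\gamma})$. Symmetrization gives
$$\frac d{dt}\sum m(n)|\hat u(n)|^2=\frac12\operatorname{Im}\sum\big(m(n_2)+m(n_4)-m(n_1)-m(n_3)\big)\hat u(n_1)\overline{\hat u(n_2)}\hat u(n_3)\overline{\hat u(n_4)}.$$
The integrated identity is valid for rough $u$, since each Fourier coefficient lies in $H^b$ and has derivative in $H^{-b'}$. In class I the weight is $O(N^{-\gamma})$. Applying Lemma 6 to $\mathbf 1_{[0,t]}u$, we see that $\sum m|\hat u|^2$ changes by at most
$$CN^{-2\sigma+8\rho}\big(N^{-\gamma}+N^{-\gamma/4}+N^{-\theta}\big)\lesssim N^{-2\sigma-92\rho}.$$

Take $m=1$ on $N'\le|n|\le N$, decreasing to zero within distance $(N/3)^{2\sigma+2\gamma}$. With (12), this proves (14).

Next take $m$ to be a tent function of the same half-width centred at a cut $\nu$. Let $P_\nu$ project onto $|n-\nu|\le H$. Using (12) again, we get $\sup_I\|P_\nu u\|\lesssim N^{-\sigma-46\rho}$. Interpolate between the time exponents $0$ and $\frac{12}{25}$, with weights $\frac16$ and $\frac56$. This gives
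$$\|\mathbf 1_IP_\nu u\|_{X^{0,2/5}}\lesssim N^{-\sigma-6\rho}.$$

*Crossing interactions are small.* A crossing quadruple in class I has all its entries within $H$ of one cut. These windows are disjoint. So the class I part of $\mathcal N_S'(u)$ is an orthogonal sum of operators $X\to X'$, each of norm
$$\lesssim N^{2\sigma}(N^{-\sigma-6\rho})^2=N^{-12\rho}.$$
Classes II and III contribute $O(N^{-\gamma/4+4\rho})$ and $O(N^{-\theta+4\rho})$. This proves the second bound in (13).

For the first bound, note that at least one of the three inputs has frequency comparable to $\max|n_i|$. The same estimates therefore hold with an extra factor $N^{-\sigma+2\rho}$. ∎

For an outer block $B$, let $\omega_B$ be the quadratic Taylor polynomial of $\omega$ at the centre of $B$. Then $\omega_B''\sim N^{-4\sigma}$. On the concentric triple of $B$,
$$|\omega-\omega_B|\lesssim N^{2\alpha-3}N^{6\sigma+9\gamma}=N^{-\alpha+9\gamma}\le N^{-1/20}. \tag{15}$$
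So on these frequencies, the norms of $X$ and $X'$ defined with $\omega$ and with $\omega_B$ are uniformly equivalent.

We use two model equations, each with a weight $\Theta$:

- **(G)** the Galerkin equation with a cutoff at most $N$, with $\Theta=\langle D\rangle^\sigma$;
- **(Q)** the untruncated equation $iv_t=\omega_B(D)v+\mathcal N(v)$, with $\Theta=N^\sigma$ and with the spaces defined by $\omega_B$.

**Lemma 8.** Let $v$ be a smooth solution of (G) or (Q) on $I=[0,T']$, with $\sup_I\|\Theta v\|\le A$ and $A\ge2$.

1. $\|\Theta v\|_X\le A^C$.

Suppose in addition that the linearized propagator $\mathcal U(t)$ from time $0$ has $L^2$ norm at most $A$ on $I$.

2. A solution $z$ of the linearized equation with forcing $F$ satisfies $\|z\|_X\le A^C(\|z(0)\|+\|F\|_{X'})$.
3. Let $\tilde v\in X$ solve the model equation with forcing $F$ and datum $v(0)$. If $N^\sigma\|F\|_{X'}\le A^{-C_1}$, for a sufficiently large $C_1=C_1(\alpha_0)$, then $\|\tilde v-v\|_X\le A^C\|F\|_{X'}$.

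*Proof.* By (11) or part 1 of Lemma 6, both models satisfy
$$\|\mathcal N(v_1,v_2,v_3)\|_{X'}\lesssim\|v_1\|_X\|\Theta v_2\|_X\|\Theta v_3\|_X,$$
with the factors in any order. Since $\langle n_4\rangle^\sigma\lesssim\sum_{i\le3}\langle n_i\rangle^\sigma$, they also satisfy $\|\Theta\mathcal N(v_1,v_2,v_3)\|_{X'}\lesssim\prod\|\Theta v_i\|_X$.

By (7), the contraction argument applies to the equation and to its linearization on intervals of length $A^{-C}$. Gluing overlapping intervals with a partition of unity costs a power of $A$. This proves part 1.

Both models are Hamiltonian, so $\mathcal U(t)$ is symplectic and $\|\mathcal U(t)^{-1}\|=\|\mathcal U(t)\|$. The propagator between any two times therefore has norm at most $A^2$. On each short interval, the forced solution with zero initial value has size $O(\|F\|_{X'})$. Propagating and summing these $A^C$ contributions bounds $\sup_I\|z\|$. The local estimate and gluing then give part 2.

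For part 3, the difference $z=\tilde v-v$ solves the linearized equation with forcing $F$ plus terms quadratic and cubic in $z$. These terms have $X'$ norm
$$\lesssim(A^C+N^\sigma\|z\|_X)N^\sigma\|z\|_X^2,$$
with corresponding bounds for differences. By part 2 and the contraction principle, there is a solution with $\|z\|_X\le A^C\|F\|_{X'}$. It equals $\tilde v-v$, because (7) on short intervals gives uniqueness in $X$. ∎

## 5. Proof of Theorem 1

Let $w_j$ solve the Galerkin equation linearized at $u_j$, with datum $P_{\le N_j}g$, where $g\in L^2$. Put $\kappa=(4C_0+2)\delta$.

**Proposition 9.** On $[0,T]$, for all $j\ge0$ and all $g$,
$$\|u_j(t)\|_{H^\sigma}\le N_j^{2\delta},\qquad\|w_j(t)\|\le N_j^\kappa\|g\|. \tag{16}$$
For $j\ge1$, the estimate (14) holds, and
$$\|P_{\le N_{j-1}}u_j-u_{j-1}\|_X\le N_j^{-\sigma-\rho/2},\qquad\|P_{\le N_{j-1}}w_j-w_{j-1}\|_X\le N_j^{-\rho/2}\|g\|. \tag{17}$$

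*Proof.* At $t=0$, (16) holds with a factor $2$ to spare, since $\|u_j(0)\|_{H^\sigma}\lesssim N_j^\delta$. For $j=0$ the equation is an ODE of dimension $O(N_*)$. So (16) holds for $j=0$ up to a time $T=T(N_*,R)$. This is the only restriction on $T$.

Assume (16) for $j-1$, and write $u=u_j$ and $w=w_j$. Let $I=[0,T']\subset[0,T]$ be the largest interval on which $\|u(t)\|_{H^\sigma}\le N^{2\delta}$. Part 1 of Lemma 8 gives
$$\|u\|_{X^{\sigma,b}}\le N^{C\delta}\le N^{\rho/4}, \tag{18}$$
so Lemma 7 applies on $I$.

*Step 1: the model solutions.* For the central block, set $v_B=u_{j-1}$. For an outer block, let $v_B$ solve (Q) with datum $P_Bf$.

Consider an outer block and put $\beta=\omega_B''/2\le1$. Undo the gauge, and remove the affine part of $\omega_B$ by a phase and a translation. Then rescale $x$ by $\beta^{-1/2}$ and divide the solution by $\sqrt2$. We obtain the NLS of Theorem 2, with period $2\pi\beta^{-1/2}$ and mass
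$$\lesssim N^{2\sigma}\|P_Bf\|^2\lesssim N^{2\delta}.$$
Differentiating the gauge adds only $O(R^2)$ to the norm of the linearized propagator. By Theorem 2, that norm is $O(N^{4C_0\delta})$.

For the central block we use the induction hypothesis. Thus, for every block,
$$\|\mathcal U_B(t)\|\le(N/2)^\kappa, \tag{19}$$
and Lemma 8 applies to each $v_B$ with $A=N^\kappa$.

*Step 2: comparison of solutions.* Let $\mathcal N_{\rm cr}$ be the sum over all crossing quadruples. Then $P_Bu$ solves the model equation of $B$ with forcing
$$F_B=P_B\mathcal N_{\rm cr}(u)+(\omega-\omega_B)(D)P_Bu-(1-P_B)\mathcal N(P_Bu).$$
For the central block only the first term is present. The last term is a sum over crossing quadruples, with output in the triple of $B$.

By (13), (15) and (18), $\|F_B\|_{X'}\lesssim N^{-\sigma-\rho}$. For small $\delta$, part 3 of Lemma 8 gives
$$\|P_Bu-v_B\|_X\le N^{-\sigma-\rho+C\delta}. \tag{20}$$
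Combining (20) for the central block with (14), we find on $I$
$$\|u(t)\|_{H^\sigma}\le(N/2)^{2\delta}+O(N^\delta)<N^{2\delta}.$$
Hence $T'=T$. This proves (14) and the first bounds in (16) and (17).

*Step 3: comparison of linearized solutions.* The function $P_Bw$ solves the model equation linearized at $v_B$, with forcing
$$\begin{aligned}G_B={}&P_B\mathcal N'_{\rm cr}(u)w+(\omega-\omega_B)(D)P_Bw-(1-P_B)\mathcal N'(P_Bu)P_Bw\\&+\big(\mathcal N'(P_Bu)-\mathcal N'(v_B)\big)P_Bw.\end{aligned}$$
For the central block, omit the second and third terms and apply $P_B$ to the fourth.

The first terms are orthogonal as $B$ varies, and their sum is controlled by (13). Each other term is at most $N^{-\rho+C\delta}\|P_Bw\|_X$ in $X'$. This follows from (15) for the second, from (13) for the third, and from (20) and the trilinear estimate for the fourth. Therefore
$$\Big(\sum_B\|G_B\|_{X'}^2\Big)^{1/2}\le N^{-\rho+C\delta}\|w\|_X,$$
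with no loss from the number of blocks.

Let $w_B=\mathcal U_B(t)P_Bg$. Part 2 of Lemma 8 gives
$$\Big(\sum_B\|P_Bw-w_B\|_X^2\Big)^{1/2}\le N^{-\rho+C\delta}\|w\|_X,\qquad\|w_B\|_X\le N^{C\delta}\|P_Bg\|.$$
By absorption, $\|w\|_X\le N^{C\delta}\|g\|$. For small $\delta$, the square sum above is thus at most $N^{-\rho/2}\|g\|$. Its central term gives the second bound in (17). Finally, (19) gives
$$\|w(t)\|\le\big((N/2)^\kappa+1\big)\|g\|\le N^\kappa\|g\|.\qquad∎$$

**Bounds for smooth solutions.** Let $f$ and $g$ be smooth. Then $u_j$ and $w_j$ converge in every $C([0,T];H^k)$ to the classical solution $u$ of (8) and its linearization $w$. This is the usual Galerkin convergence in the algebra $H^k$. Telescoping (17) gives
$$\|P_{\le N_j}u-u_j\|_X\lesssim N_j^{-\sigma-\rho/2},\qquad\|P_{\le N_j}w-w_j\|_X\lesssim\|g\|.$$
Combine these with (14), (16) and (18), taking $\delta$ so small that $\kappa<\rho/2$. We obtain
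$$\|u\|_{X^{\sigma-\rho/2,b}}\lesssim1,\qquad\sup_t\|w(t)\|_{H^{-\rho}}\lesssim\|g\|, \tag{21}$$
$$\sup_t\|P_{>3M}u(t)\|_{H^r}\lesssim\|P_{>M}f\|_{H^r}+M^{-\rho/2}\qquad(M\ge2N_*,\ 0\le r\le\sigma). \tag{22}$$
The cuts depend on $f$, but $T$ and these estimates are uniform on the ball. Integrating the second bound in (21) along the segment from $f$ to $\tilde f$ proves part 3 of Theorem 1 for smooth data.

**Existence and continuity.** For general $f$, consider the solutions with data $P_{\le k}f$. They are Cauchy in $C_tH^{-\rho}$ by the estimate just proved. By (22) they are Cauchy in $C_tH^s$.

By (21) and interpolation, they also converge in $X^{\sigma-\rho,b'}$, and the limit lies in $X^{\sigma-\rho/2,b}$. Hence the limit solves (8) and conserves mass. Part 3 and (22) pass to the limit, and together they give continuity in $H^s$.

**Uniqueness.** Let $\tilde u$ be any solution with datum $f$ in the stated class. For all large $j$ it satisfies the hypothesis of Lemma 7. So $P_{\le N_{j-1}}\tilde u$ solves the Galerkin equation with forcing of $X'$ norm at most $N_j^{-\sigma-\rho}$. By (16) and part 3 of Lemma 8,
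$$\|P_{\le N_{j-1}}\tilde u-u_{j-1}\|_X\to0.$$
Thus $\tilde u=\lim u_j$, which determines $\tilde u$. This proves Theorem 1. ∎

**Proof of the Corollary.** Take $\alpha_0=\frac34$ and $\alpha_*=1-2\delta$. For $\alpha\ge\alpha_*$ we have $\sigma\le\delta$, so Theorem 1 applies with $s=0$. The existence time depends only on the conserved mass, so the solution is global. Estimate (22) gives persistence of regularity and continuous dependence in $H^r$ for $0\le r\le\sigma$. The range $r\ge\sigma$ is [11, Theorem 1.1]. ∎

## 6. Proof of Theorem 3

We use the small-dispersion method of Christ, Colliander and Tao [3]. Let $N$ be a large integer and $c>0$ a small constant. Put $K=N^{2\sigma}$ and $A=cN^{\sigma-s}$, and write
$$u(t,x)=Ae^{i(Nx-\omega(N)t)}\psi\big(A^2t,\,K(x-\omega'(N)t)\big).$$
Then $\psi(\tau,y)$ solves
$$i\psi_\tau=A^{-2}\mathcal L\psi+\mu|\psi|^2\psi\quad\text{on }\mathbb R/2\pi K\mathbb Z.$$
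The symbol of $\mathcal L$ is $\omega(N+K\xi)-\omega(N)-\omega'(N)K\xi$. Uniformly in $N$ and $\xi$, it is $O(\xi^2)$ and equals $\beta\xi^2+O(N^{-\alpha}|\xi|^3)$, where now $\beta=\alpha(2\alpha-1)$. If $\psi$ is bounded in $H^1(dy)$, then as $N\to\infty$,
$$\|u\|_{H^s}=c(2\pi)^{-1/2}\|\psi\|_{L^2(dy)}+o(1). \tag{23}$$

Let $\psi(0)=\chi\in C_c^\infty(\mathbb R)$ be real, and put $\psi_0=\chi e^{-i\mu\tau\chi^2}$. We claim that for each fixed $k$ and all large $N$,
$$\|\psi(\tau)-\psi_0(\tau)\|_{H^1}\le A^{-1}\qquad(0\le\tau\le k\log A). \tag{24}$$

To prove this, construct an approximate solution $\sum_{j\le n}A^{-2j}\psi_j$ by matching powers of $A^{-2}$, with $\psi_j(0)=0$ for $j\ge1$. The function $z=e^{i\mu\tau\chi^2}\psi_j$ solves
$$iz_\tau=\mu\chi^2(z+\bar z)+F_j,$$
where $F_j$ depends only on the earlier terms. This linear ODE is nilpotent. So every Sobolev norm of $\psi_j$ grows at most polynomially in $\tau$, uniformly in $N$. The residual is $O(A^{-2n-2}\langle\tau\rangle^{C_n})$ in $H^1$.

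Energy estimates for the error, first in $L^2$ and then in $H^1$, lose a factor $e^{C\tau}$. The rate $C$ does not depend on $n$, because the approximate solution is bounded by $\|\chi\|_\infty+1$. Taking $n$ large in terms of $k$, a continuity argument proves (24).

The corresponding times $t=\tau/A^2$ tend to zero, so they lie in $[0,T]$.

*Part 1.* Compare the data $\chi$ and $(1+\varepsilon)\chi$, with $\chi\ne0$, at $\tau=1/\varepsilon$. Let $N\to\infty$ and use (23) and (24). The data lie in the ball when $c$ is small, and their $H^s$ distance is $O(\varepsilon)$. The distance between the solutions tends to
$$c(2\pi)^{-1/2}\|\chi(1-e^{-2i\mu\chi^2})\|_2+O(\varepsilon).$$
Since $\varepsilon$ is arbitrary, uniform continuity fails.

*Part 2.* This is modulational instability. Take $\mu=-1$ and $0\le\chi\le1$, with $\chi=1$ on $[-1,1]$. The linearized equation is
$$iz_\tau=A^{-2}\mathcal Lz-2|\psi|^2z-\psi^2\bar z.$$
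Its $L^2$ growth rate is at most $\|\psi\|_\infty^2\le1+O(A^{-1})$.

Let $g=\chi_1(y)\cos(Ay/\sqrt\beta)$, with $\chi_1\in C_c^\infty(-1,1)$ real and nonzero. Then
$$\|(A^{-2}\mathcal L-1)g\|_2\lesssim A^{-1}+AN^{-\alpha}\lesssim A^{-1}.$$
By (24), the function $e^{i\pi/4}e^{(1+i)\tau}g$ solves the linearized equation up to an $L^2$ error $O(A^{-1}e^\tau)$. By Duhamel's formula, the exact solution with the same datum satisfies $\|z(\tau)\|_2\sim e^\tau$ for $\tau\le k\log A$.

Differentiating the equation and using (24) gives
$$\partial_\tau\|z_y\|_2\le(1+O(A^{-1}))\|z_y\|_2+C\langle\tau\rangle\|z\|_2.$$
Hence $\|z(\tau)\|_{H^1}\lesssim Ae^\tau$.

Let $w$ be the corresponding linearized solution of (1), and take $t=kA^{-2}\log A$. Since $AK\le N$, we have $\|w(0)\|_{H^r}\lesssim N^r\|w(0)\|$ and $\|w(t)\|_{H^1}\lesssim N\|w(t)\|$. By interpolation, for $r\ge0$,
$$\|w(t)\|_{H^{-r}}\gtrsim N^{-r}\|w(t)\|\gtrsim N^{-2r}A^k\|w(0)\|_{H^r}.$$
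If $k>2r/(\sigma-s)$, the factor $N^{-2r}A^k$ tends to infinity. This rules out the Lipschitz estimate. ∎

## References

1. J. Bourgain, *Approximation of solutions of the cubic nonlinear Schrödinger equations by finite-dimensional equations and nonsqueezing properties*, Int. Math. Res. Not. (1994).
2. Y. Cho, G. Hwang, S. Kwon, S. Lee, *Well-posedness and ill-posedness for the cubic fractional Schrödinger equations*, Discrete Contin. Dyn. Syst. 35 (2015), 2863–2880.
3. M. Christ, J. Colliander, T. Tao, *Ill-posedness for nonlinear Schrödinger and wave equations*, arXiv:math/0311048.
4. M. Christ, J. Colliander, T. Tao, *Instability of the periodic nonlinear Schrödinger equation*, arXiv:math/0311227.
5. S. Demirbas, M. B. Erdoğan, N. Tzirakis, *Existence and uniqueness theory for the fractional Schrödinger equation on the torus*, arXiv preprint (2013).
6. P. Deift, X. Zhou, *A steepest descent method for oscillatory Riemann–Hilbert problems*, Ann. of Math. 137 (1993).
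7. Y. Feng, Y. Wu, *Temporal error growth of Strang splitting method for the periodic cubic NLS*, arXiv:2609.15912.
8. J. Garnett, D. Marshall, *Harmonic Measure*, Cambridge University Press, 2005.
9. J. Ginibre, Y. Tsutsumi, G. Velo, *On the Cauchy problem for the Zakharov system*, J. Funct. Anal. 151 (1997).
10. D. J. Kaup, *Closure of the squared Zakharov–Shabat eigenstates*, J. Math. Anal. Appl. 54 (1976).
11. A. Megretski, N. Skouloudis, *Global well-posedness for the periodic fractional cubic NLS in 1D*, arXiv:2508.01204.
12. T. Tao, *Nonlinear Dispersive Equations*, CBMS 106, American Mathematical Society, 2006.
13. V. E. Zakharov, A. B. Shabat, *Interaction between solitons in a stable medium*, Soviet Phys. JETP 37 (1973).
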